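# Magnetisation Plateau of Lieb–Mattis Ferrimagnets in All Dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every periodic, unfrustrated Heisenberg ferrimagnet has a nonzero lower critical field $H_{c1}$. The dimension, the unit cell, the spins and the antiferromagnetic couplings are arbitrary. In particular, the $(1,\frac12)$ ferrimagnet on any hypercubic lattice and the spin-$\frac12$ antiferromagnet on the Lieb and dice lattices have a plateau at one third of saturation. For two spins per cell and coordination number $z$, we also show that the whole $T=0$ magnetisation curve lies within a field $\sqrt z\,J$ of the classical one. The proofs combine stable polynomials with a loop representation and use no numerical input.

&nbsp;

A bipartite Heisenberg antiferromagnet whose sublattices carry unequal total spins is a ferrimagnet. Lieb and Mattis [1] showed that its ground state spin equals the imbalance and that raising the spin costs energy. Their argument does not prevent this cost from vanishing in the thermodynamic limit. Whether the spontaneous magnetisation stays constant in a small field is therefore a separate question.

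Spin wave theory predicts a gap for the spin-raising excitations, and hence a plateau. Maisinger *et al.* [2] located the end of this plateau for the $(1,\frac12)$ chain at $H_{c1}=1.76(1)J$, using the transfer matrix DMRG. Series expansions give gaps of $2.5775(8)J$ and $3.505(10)J$ on the square and cubic lattices [3].

Rigorous results are more limited. Ferrimagnetic long-range order is known [4]. Lee–Yang methods [5] have recently produced gaps for bipartite antiferromagnets [6–8], but these gaps are induced by a staggered field and vanish with it. The proof of the Haldane gap and its extensions [9] start from finite-size input for the particular model. We know of no published result that covers isotropic ferrimagnets on general lattices.

We consider a connected bipartite lattice, with sublattices $A$ and $B$, on which $\mathbb Z^d$ acts freely ($d\ge1$), with finitely many sites and bonds per cell. The sublattices, the spins $S_x$ and the couplings $J_{ab}>0$ are periodic. On the torus of $N=L^d$ cells,

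$$\mathcal H=\sum_{\text{bonds }ab}J_{ab}\,\mathbf S_a\cdot\mathbf S_b,\qquad m_0=\sum_{a\in A\cap\text{cell}}S_a-\sum_{b\in B\cap\text{cell}}S_b>0 .$$

Let $E(M)$ be the lowest energy at $S^z_{tot}=M$, and put $M_0=Nm_0$.

Our main result is that *there is a $\Delta>0$, independent of $L$, such that*

$$E(M_0+k)-E(M_0)\ge k\Delta\qquad\text{for all }k\ge0. \tag{1}$$

With the Zeeman term $-HS^z_{tot}$, the magnetisation per cell is thus exactly $m_0$ for $0<H<\Delta$.

The second result is explicit. Let the cell contain two spins $S>s$, each with $z$ distinct neighbours at displacements $\pm\boldsymbol\delta$ (the sign depending on the sublattice), and let $J=1$. *Then, for $M_0\le M<N(S+s)$,*

$$\Big|E(M+1)-E(M)-z\,\frac{M+\frac12}{N}\Big|\le\frac1N\sum_{\mathbf k}\Big|\sum_{\boldsymbol\delta}e^{i\mathbf k\cdot\boldsymbol\delta}\Big|\le\sqrt z. \tag{2}$$

***Analytical results.*** Replace each spin $S_x$ by $2S_x$ spins $\frac12$, each coupled to all constituents of the neighbouring spins. Rotate the $B$ spins by $\pi$ about the $z$ axis. A bond term becomes $J_e(\frac14-\frac12|e\rangle\langle e|)$, with $|e\rangle=|{\uparrow\downarrow}\rangle+|{\downarrow\uparrow}\rangle$.

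By the Perron–Frobenius theorem, each sector has a unique ground state $\psi_M$, with positive amplitudes. It is symmetric in the constituents of each spin, so $E(M)$ is unchanged. By [1], $\phi=\psi_{M_0}$ is a global ground state, $\psi_M$ has total spin $M$ for $M\ge M_0$, and

$$\Delta_L=E(M_0+1)-E(M_0)>0.$$

From now on $\Lambda$ is the set of spin-$\frac12$ sites, and $S^\pm$ refer to the rotated basis. Brackets denote expectations in $\phi$, ordered in imaginary time. For space-time points $x,y$ we put $G(x,y)=\langle S_y^-S_x^+\rangle\ge0$.

Encode a state by $f_\psi(\zeta)=\sum_U\psi(U)\prod_{x\in U}\zeta_x$, where $U$ is the set of up spins. A polynomial is *stable* if it has no zero with all variables in the open upper half plane. We use two known facts.

- A linear map on multi-affine polynomials sends stable polynomials to stable ones, or to zero, if its *symbol* is stable. The symbol is the image of $\prod_x(\zeta_x+\zeta_x')$ [10].
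- A nonzero quadratic form with nonnegative coefficients is stable if and only if it has exactly one positive eigenvalue [11].

The symbol of $1+\epsilon|e\rangle\langle e|$ is

$$(\zeta_a+\zeta_a')(\zeta_b+\zeta_b')+\epsilon(\zeta_a+\zeta_b)(\zeta_a'+\zeta_b'),$$

with eigenvalues $1+\epsilon,\,0,\,-\epsilon,\,-1$. By the Trotter formula and Hurwitz's theorem, $e^{-t\mathcal H}$ preserves stability. Apply it to an elementary symmetric polynomial in $(\zeta,\lambda)$, rescale $\lambda$, and let $t\to\infty$. This shows that $f_{\psi_M}$ and $f_{\psi_{M+1}}+\lambda f_{\psi_M}$ are stable.

Next apply $e^{-t\mathcal H}$ to $\prod_x(1+\zeta_x)$ and set all variables equal. The result has only real roots, so its coefficients are log-concave. Their exponential decay rates in $t$ are the $E(M)$, so $E(M)$ is convex, as in Wei's concavity theorem [8]. It therefore suffices to prove (1) for $k=1$.

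The following operations also have stable symbols, with the $\lambda$'s as additional variables. Here $P^{\uparrow},P^{\downarrow}$ are the one-site projectors.

| operation | symbol |
|---|---|
| $\lambda_1+S^+$ | $\lambda_1\zeta+\lambda_1\zeta'+\zeta\zeta'$ |
| $1+\lambda_2S^-$, or $1+S^-$ | $\zeta+\zeta'+\lambda_2$, or $\zeta+\zeta'+1$ |
| $O=\lambda_3P^\uparrow+\lambda_4P^\downarrow+S^++\lambda_3\lambda_4S^-$ | $(\zeta+\lambda_4)(\zeta'+\lambda_3)$ |
| pairing with $\phi$ | $f_\phi(1/\zeta')\prod_x\zeta_x'$ |

They yield three inequalities.

First, let $X,Y$ be disjoint sets of sites at time $0$. Let $Q_k$ be the sum of $\langle\prod_{Y'}S^-\prod_{X'}S^+\rangle$ over all $k$-element subsets $X'\subset X$ and $Y'\subset Y$. The polynomial

$$\Big\langle\prod_Y(1+S^-)\prod_X(\lambda+S^+)\Big\rangle=\sum_kQ_k\lambda^{|X|-k}$$

has only real roots, nonnegative coefficients and $Q_0=1$. Thus the $Q_k$ are elementary symmetric functions of nonnegative numbers, and

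$$Q_k\le Q_1^k/k!\,. \tag{3}$$

Second, take distinct space-time points $x,y,u$, and put $G^{\uparrow,\downarrow}=\langle S_y^-P_u^{\uparrow,\downarrow}S_x^+\rangle$. Conservation of $S^z_{tot}$ reduces $\langle(1+\lambda_2S_y^-)O_u(\lambda_1+S_x^+)\rangle$ to the stable form

$$\lambda_1\lambda_3\langle P_u^\uparrow\rangle+\lambda_1\lambda_4\langle P_u^\downarrow\rangle+\lambda_2\lambda_3G^\uparrow+\lambda_2\lambda_4G^\downarrow+\lambda_1\lambda_2G(u,y)+\lambda_3\lambda_4G(x,u).$$

Its determinant is nonpositive. Up to a positive factor it equals $\sum_i\alpha_i^2-2\sum_{i<j}\alpha_i\alpha_j$, where

$$\alpha_1=\langle P_u^\downarrow\rangle G^\uparrow,\qquad\alpha_2=\langle P_u^\uparrow\rangle G^\downarrow,\qquad\alpha_3=G(x,u)G(u,y).$$

Hence $|\sqrt{\alpha_1}-\sqrt{\alpha_2}|\le\sqrt{\alpha_3}$. The Schwarz inequality gives $\sqrt{\alpha_1}+\sqrt{\alpha_2}\le\sqrt{G(x,y)}$. Multiplying these two bounds, we obtain

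$$\big|\langle S_y^-S_u^zS_x^+\rangle-\langle S_u^z\rangle G(x,y)\big|\le\sqrt{G(x,y)G(x,u)G(u,y)}. \tag{4}$$

Third, write $G_t(x,y)$ for sites $x,y$ with $y$ later by a time $t>0$. In (4), sum over all $u$ at one intermediate time. The terms inside the modulus add up to $G(x,y)$, because $S_x^+$ raises the magnetisation by one. This gives an inequality of Simon–Lieb type [12] for $\sqrt G$:

$$\sqrt{G_{t+t'}(x,y)}\le\sum_u\sqrt{G_t(x,u)}\,\sqrt{G_{t'}(u,y)}.$$

So $\kappa(t)=\max_x\sum_y\sqrt{G_t(x,y)}$ is submultiplicative. Also $G_t(x,x)\ge\langle\psi_{M_0+1}|S_x^+|\phi\rangle^2e^{-t\Delta_L}$, and the overlap is positive. Comparing $\kappa(nt)\le\kappa(t)^n$ with this bound as $n\to\infty$ gives

$$\kappa(t)\ge e^{-t\Delta_L/2}\qquad(t>0). \tag{5}$$

We now derive (2). Normalise the amplitudes of $\psi_M$, not their squares, to a probability distribution. Taking the overlap of $\mathcal H\psi_M=E(M)\psi_M$ with the all-ones vector gives

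$$E(M)=2\sum_{ab}\mathbb E_M[S_a^zS_b^z]+\text{const},$$

where we may group the constituents back into the original spins.

In the rotated basis the highest-weight condition reads $S_A^+\psi_M=S_B^+\psi_M$. Summing its components shows that $A$ and $B$ contain equally many down spins on average. The mean spins are therefore $\frac12[M/N\pm(S-s)]$, and each grows by $1/2N$ when $M$ grows by one. Let $\Gamma$ be the corresponding change of the covariance matrix of the $2N$ spins, and let $\mathsf A$ be the adjacency matrix. Then

$$E(M+1)-E(M)=z\,(M+\tfrac12)/N+\operatorname{Tr}\mathsf A\Gamma .$$

To bound $\Gamma$, consider $F=f_{\psi_{M+1}}/f_{\psi_M}$. It is homogeneous of degree one, and $\operatorname{Im}F\ge0$ when all variables lie in the upper half plane. For a real vector $\mathbf v$, it follows that

$$F(t\mathbf 1+\mathbf v)=c't+c''-\sum_i\frac{c_i}{t-t_i},\qquad c_i\ge0.$$

Comparing the $1/t$ terms with those of $tF(\mathbf 1+\mathbf v/t)$ shows that the Hessian of $F$ at $\mathbf 1$ is negative semidefinite.

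Now take $\zeta=e^{\mathbf h}$, with one $h$ for each original spin. At $\mathbf h=0$, the gradient of $\ln F$ has entries $1/2N$ and its Hessian is $\Gamma$. The chain rule gives $\Gamma\le1/2N$. The same argument applied to $1/F(1/\zeta)$ gives $-\Gamma\le1/2N$. Hence $|\operatorname{Tr}\mathsf A\Gamma|\le\operatorname{Tr}|\mathsf A|/2N$, which is the first bound in (2). The second is the Schwarz inequality.

For large $L$ the middle term of (2) tends to $4/\pi$ on the chain and to $16/\pi^2$ on the square lattice. For $(1,\frac12)$ spins this gives $0.37<H_{c1}<3.63$ on the square lattice and $0.55<H_{c1}<5.45$ on the cubic lattice, consistent with [3]. The lower bound is useless when $z(S-s)$ is small, and (2) does not cover larger cells. The general case needs a different argument.

***Loop representation results.*** We show that strands of the loop representation rarely run against the majority direction for a long time, and then apply (5). Constants $C,c>0$ depend only on the model and on any subscripts shown, never on $L$. Distances are graph distances. A cell has $q=q_A+q_B$ sites, with $q_A>q_B$.

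*(i) The representation.* We use the loops of Aizenman and Nachtergaele [13] with valence bond boundary conditions [14]. A *pairing* is an injective map $V:B\to A$. The state $|V\rangle$ carries $|{\uparrow\downarrow}\rangle+|{\downarrow\uparrow}\rangle$ on each pair and $\uparrow$ on each unpaired $A$ site.

The operator $|e\rangle\langle e|$ doubles $|V\rangle$ if the ends of $e$ are paired. Otherwise it pairs them, and either pairs their former partners or leaves the single former partner unpaired. Thus $\sum_eJ_e|e\rangle\langle e|$ acts on pairings by a nonnegative matrix. Choose a nonnegative, translation invariant eigenvector $c_V$ of this matrix. Then $\sum_Vc_V|V\rangle$ is a nonnegative eigenvector of $\mathcal H$, so it is proportional to $\phi$.

On a time interval, a configuration consists of pairings $V$ at the bottom and $W$ at the top, and of *links* placed on bonds at various times. Its weight is $c_Vc_W2^{\#\text{closed loops}}$ relative to Poisson processes of rates $J_e/2$.

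Strands run up on $B$ and down on $A$, and they turn at links and at boundary pairs. An *open* strand starts at an unpaired site of $W$ and ends at an unpaired site of $V$. The parts below and above time $t$ induce pairings $V_t$ and $W_t$. Because $c_V$ is an eigenvector, the laws on different intervals are consistent and define a stationary process. A link changes the number of closed loops by at most one. Therefore:

> Given everything else, the intensity of links on $e$ lies between $J_e/4$ and $J_e$. (FE)

Spin configurations are colourings of the strands, as Néel ($A$ up, $B$ down) or reversed. Open strands are Néel at both ends. An inserted $S^+$ starts a reversed segment, and an inserted $S^-$ ends one. Hence, for distinct points,

$$G(x,y)=\mathbb E[w\,1(x\to y)]. \tag{6}$$

Here $x\to y$ means that $y$ lies ahead of $x$ on its strand, and $w$ is $\frac12$ on closed strands and $1$ on open ones. If $\sigma_u=\pm2S_u^z$ is the staggered spin, then $\langle\sigma_u\rangle=\mathbb P(u\text{ is on an open strand})$.

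At time $0$, call an $A$ site *free* if it is unpaired in $V_0$. For any other site $x$, let $\pi(x)$ be the next site at which its strand crosses time $0$. The map $\pi$ is injective. The *orbit* of $x$ is $x,\pi(x),\pi^2(x),\dots$, and $n(x)$ is its number of distinct sites. We write

$$\operatorname{Av}f=|\Lambda|^{-1}\sum_x\mathbb Ef(x),\qquad\nu=\operatorname{Av}n\ge1.$$

By periodicity, $\sum_{y\ne x}G(x,y)\le q\nu$ at equal times.

For each fixed $t\neq0$, the strand ahead of $(x,0)$ crosses time $t$ at most $2\nu$ times on average. Indeed, by (6) this average is at most $2|\Lambda|^{-1}\sum_{x,y}G((x,0),(y,t))$, and that sum decreases with $|t|$ by the spectral theorem.

*(ii) Upward crossings.* A *move* leads from $x$ to a neighbour or to $\pi(x)$; moves of the first kind are *jumps*. Let $h_j$ be the mean fraction of sites from which no free site can be reached in $j$ moves, when $\pi$ is used only on $A$ sites. These moves depend only on $V_0$.

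Give a cell rank $0$ if it contains a free site. Give it rank at most $i+1$ if one of its $A$ sites is paired into a cell of rank at most $i$. Let $N_i$ be the number of cells of rank greater than $i$. Counting pairs gives $q_AN_{i+1}\le q_BN_i$. The sites of a cell are a bounded distance apart, so

$$h_j\le Ce^{-cj}. \tag{7}$$

Let $|\Lambda|\rho(t)$ be the mean number of strand segments that cross the slab $[0,t]$ from bottom to top. Each crossing of $[0,t+1]$ continues a crossing of $[0,t]$.

Suppose the endpoint of a crossing of $[0,t]$ has a self-avoiding path of at most $j$ such moves, with respect to $V_t$, to a free site. Require that, during $(t,t+1)$, the only links touching this path are one link for each jump. This link must lie in the later half of the interval if the jump starts on $B$, and in the earlier half if it starts on $A$. By (FE), this has conditional probability at least $e^{-Cj}$.

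The strand then follows the path and leaves through the free site without reaching time $t+1$. Hence $\rho(t+1)\le\rho(t)-e^{-Cj}(\rho(t)-h_j)$, and for $j\ge1$,

$$\rho(t)\le h_j+\exp(-e^{-Cj}\lfloor t\rfloor). \tag{8}$$

In particular $\rho(t)\to0$, uniformly in $L$.

*(iii) Rerouting.* Fix $0<\eta<1$ and integers $j,m\ge1$. A site is *quiet* if no link touches it during $(-\eta,\eta)$. A site $y$ is *good* if a self-avoiding path $\mathcal P$ of at most $j$ moves, through quiet sites, leads from $y$ to a site $u$ on an open strand with $n(u)\le m$. Let $g(x)$ be the number of good sites in the orbit of $x$.

Let $K=K_j$ bound the number of sites from which a given site can be reached in at most $j$ moves. Such a bound exists because $\pi$ is injective. We claim that, for integers $i\ge0$,

$$\mathbb E\,(g(x)-Ki)_+\le C_{j,\eta}\,m\;\mathbb P(n(x)>i). \tag{9}$$

For each good $y$ in the orbit of $x$, fix a path $\mathcal P$. Let $v$ be the first site of the orbit of $x$ that lies on $\mathcal P$. Let $v'$ be the last site of the orbit of $u$ that lies on the part of $\mathcal P$ from $v$ to $u$.

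Form a route by following the orbit of $x$ to $v$, then $\mathcal P$ to $v'$, and then the orbit of $v'$ to its free end. This route is self-avoiding: if its last part met its first part, the orbit of $u$ would visit $v$ after $v'$.

For each jump of the route, insert a link on its bond. Place it in $(0,\eta)$ if the jump starts on $B$, and in $(-\eta,0)$ if it starts on $A$. Since the sites are quiet, the link turns this jump into a step of $\pi$. It changes only the arcs that previously left the jump's source or entered its target. By self-avoidance, the route uses neither of these elsewhere. So the route is now the orbit of $x$.

At most $K$ sites $y$ produce the same $v$. For all but $Ki$ of them, at least $i$ sites precede $v$, and the new configuration has $n(x)>i$.

Conversely, in the new configuration $v$ is among the last $j+m$ sites of the orbit, and the jumps are among the next $j$ steps. These data determine the inserted links, hence the old configuration, and leave at most $K$ choices of $y$. There are thus at most $(j+m)2^jK$ preimages. By (FE), inserting at most $j$ links in prescribed half-windows reduces probabilities by a factor no smaller than $c_{j,\eta}$. Summing over $y$ and over the bonds and half-windows used proves (9).

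*(iv) Typical orbits are small.* Take $m=1$. The mean fraction of sites that are not good is at most $h_j+C_j\eta$. If $n(x)>2D$, then either $g(x)\ge D$, or at least $D$ of the first $2D$ sites of the orbit are not good. Using (9) with $i=0$, and the injectivity of $\pi$, we get

$$\operatorname{Av}1(n>2D)\le C_{j,\eta}/D+2h_j+2C_j\eta .$$

Choosing $j$, then $\eta$, then $D$, we see that the left side tends to zero uniformly in $L$.

An arc from $x$ to $\pi(x)$ that covers a distance greater than $R$ either leaves the slab $[-t,t]$ or uses more than $R$ links inside it. Each link is passed at most twice, so such arcs have mean density at most $2\rho(t)+Ct/R$. Apply this to the first $2D$ arcs of an orbit. It follows that

$$\chi(R)=\sup_L\operatorname{Av}1(\text{the orbit of }x\text{ reaches distance }R\text{ from }x)\longrightarrow0\quad(R\to\infty). \tag{10}$$

*(v) The transverse correlation is uniformly summable.* This is the central step, since (10) does not yet control the mean $\nu$. At equal times put

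$$T(R)=|\Lambda|^{-1}\sum_{\operatorname{dist}(x,y)>R}G(x,y).$$

We show that for every $\epsilon>0$ there is an $R$ with $T(R)\le\epsilon\nu$ for all $L$.

Fix a large $r$. We may assume $L\ge r$, since otherwise $T(R)=0$ for large $R$. Let

$$\Sigma=|\Lambda|^{-1}\sum_{x,u,y}\langle S_y^-\sigma_uS_x^+\rangle,$$

where $0<\operatorname{dist}(x,u)\le r$ and $y$ is farther than $R$ from both $x$ and $u$.

Free sites lie on open strands, so $\langle\sigma_u\rangle\ge0$ sums to at least $q_A-q_B$ over each cell. By (6) and (10), $\sum_u\sqrt{G(x,u)}\le r^d\delta(r)$, where $\delta(r)\to0$ uniformly in $L$. Inequality (4), with the Schwarz inequality in $y$, therefore gives

$$\Sigma\ge c\,r^d\,T(R+r)-C\,r^d\,\delta(r)\,\nu. \tag{11}$$

In terms of strands, $\langle S_y^-\sigma_uS_x^+\rangle$ is the mean of $w\,1(x\to y)$ times a sign. The sign is $0$ if $u$ is on another closed strand, $-1$ if $u$ is on the segment from $x$ to $y$, and $+1$ otherwise.

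If $x$ and $u$ are on the same strand and both lead to $y$, the term cancels against the one with $x$ and $u$ exchanged. What remains is the event that $x\to y$, that $u$ is on an open strand, and that the orbit of $u$ avoids the segment from $x$ to $y$. We split this event according to $n(u)$.

If $n(u)>m$, there are at least $m$ sites $y'$ after $u$ in its orbit. Each gives a colouring of weight $w$ in $\langle S_y^-S_{y'}^-S_x^+S_u^+\rangle$. By (3) with $X=\{x,u\}$, these expectations sum over $y,y'$ to at most $2Q_2\le(2q\nu)^2$. So this case contributes at most $Cr^d\nu^2/m$ to $\Sigma$.

If $n(u)\le m$, then $x$ is *near*, by which we mean that it is within distance $r$ of a site on an open strand with $n\le m$. For any $D$, this case contributes at most

$$Cr^d\{D\chi(R)+I\},\qquad I=\operatorname{Av}\big[n\,1(x\text{ near},\ n>D)\big].$$

To bound $I$, let $g_1(x)$ count the near sites in the orbit of $x$. For a strand $\gamma$, let $\ell_\gamma$ count its sites at time $0$, and let $g_\gamma$ count the near ones. Write $\ell(x)=\ell_\gamma$ for $x\in\gamma$. Then

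$$\ell_\gamma^2\le2\sum_{x\in\gamma}n(x),\qquad g_\gamma^2\le2\sum_{x\in\gamma}g_1(x).$$

In particular $\operatorname{Av}\ell\le2\nu$. The Schwarz inequality gives

$$I\le|\Lambda|^{-1}\,\mathbb E\sum_{\gamma:\,\ell_\gamma>D}\ell_\gamma g_\gamma\le2\big(\nu\operatorname{Av}[g_1\,1(\ell>D)]\big)^{1/2}.$$

Now $g_1\le g+g_2$. Here $g$ is taken from (iii) with $j=r$, and $g_2$ counts the sites of the orbit within distance $r$ of a site that is not quiet. Choose $D=\beta^2m$ and $i=\beta m$, with $\beta$ an integer. Then (9) and Markov's inequality give

$$\operatorname{Av}[g\,1(\ell>D)]\le\frac{2Ki\nu}{D}+\frac{C_{r,\eta}m\nu}{i}\le\frac{C_{r,\eta}\,\nu}{\beta}.$$

Next, $g_2$ is at most $C_r$ times the number of links $(e,t)$, $|t|<\eta$, such that the orbit comes within distance $r$ of $e$. By (FE), the mean of this number is at most $\sum_eJ_e\int_{-\eta}^\eta dt$ of the probability that the orbit does so after a link is added at $(e,t)$.

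Adding a link leaves the strand unchanged until it reaches that link. So, in the original configuration, either the orbit already comes within distance $r$ of $e$, or the strand passes an end of $e$ at time $t$. Summing over $e$ and using the last paragraph of (i) gives $\operatorname{Av}g_2\le C_r\eta\nu$.

Combine these bounds with (11), and take $m=\lceil\nu/\theta\rceil$ with $0<\theta<1$. We obtain

$$\frac{T(R+r)}{\nu}\le C\Big[\delta(r)+\theta+\Big(C_r\eta+\frac{C_{r,\eta}}{\beta}\Big)^{1/2}+\frac{\beta^2}{\theta}\chi(R)\Big].$$

Choosing $r,\theta,\eta,\beta,R$ in this order makes the right side smaller than $\epsilon$, as claimed.

Finally, (6) gives $\nu\le CR^d+2T(R)$. Taking $\epsilon=\frac14$ shows that $\nu\le C$. Consequently

$$\sup_LT(R)\longrightarrow0\qquad(R\to\infty). \tag{12}$$

*(vi) Free sites are close by.* Suppose a cube of $l^d$ cells, with $l<L$, contains no free site. Then at least $l^d$ of its $A$ sites are paired outside it. Let $Y$ be the complement of the cube, and let $X$ be the set of sites farther than $R$ from $Y$. For $l\ge l_0(R)$, at least $k=\lceil l^d/2\rceil$ sites $a\in X$ have $\pi(a)\in Y$.

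Colour $k$ of these arcs as reversed, and the rest of their strands as Néel. This contributes to $Q_k$ with relative weight at least $2^{-k}$. Since $Q_1\le q^2l^dT(R)$, inequality (3) gives

$$\mathbb P(\text{no free site in the cube})\le2^kQ_k\le\big(4e\,q^2\,T(R)\big)^k.$$

By (12), the base can be made as small as we like. A cube with $l\ge L$ always contains a free site. Thus (7) improves to $h_j\le C_pe^{-pj}$ for every $p$. In (8) we now take $j$ to be a small multiple of $\ln t$, so that $e^{-Cj}\ge t^{-1/2}$. This gives

$$\rho(t)\le C_p\,t^{-p}\qquad\text{for every }p. \tag{13}$$

*(vii) The gap.* Put $\xi=1/\Delta_L$ and suppose $\xi\ge1$. We first localise $G$ in space, by the filtering method of Hastings and Koma [15].

In real time $\tau$, write $\langle[S_y^-(\tau),S_x^+]\rangle=\int e^{-i\omega\tau}d\mu(\omega)$. The first ordering in the commutator contributes frequencies $\omega\ge\Delta_L$, and the second contributes $\omega\le0$. For $t=\xi$ or $2\xi$, choose a smooth function $\Phi(s)$ that vanishes for $s\le0$ and equals $e^{-st/\xi}$ for $s\ge1$. It can be chosen independently of $L$, and

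$$G_t(x,y)=\int\Phi(\xi\omega)\,d\mu(\omega)=\int\hat\Phi(s)\,\langle[S_y^-(\xi s),S_x^+]\rangle\,ds .$$

The Fourier transform $\hat\Phi$ decays faster than any power. The commutator has norm at most $2$, and at most $Ce^{C|\tau|-\operatorname{dist}(x,y)}$ by the Lieb–Robinson bound [16]. Split the integral at $|s|=c\operatorname{dist}(x,y)/\xi$. For $t=\xi,2\xi$ and every $p$, this yields

$$G_t(x,y)\le C_p\operatorname{dist}(x,y)^{-p}\qquad\text{when }\operatorname{dist}(x,y)\ge\xi^2. \tag{14}$$

A strand from $(x,0)$ to $(y,2\xi)$ contains an upward crossing of $[\xi,2\xi]$, starting at some site $b$. For each fixed $b$, this has probability at most $q\rho(\xi)$, and also at most $2G_\xi(x,b)$ by (6). Hence, by (13) and (14), for all $x,y$ and every $p$,

$$G_{2\xi}(x,y)\le C\xi^{2d}\rho(\xi)+2\sum_{\operatorname{dist}(x,b)>\xi^2}G_\xi(x,b)\le C_p\,\xi^{-p}.$$

Use this bound for $\operatorname{dist}(x,y)\le\xi^2$, and (14) at larger distances. With $p$ large, we get $\kappa(2\xi)\le C/\xi$. But (5) says that $\kappa(2\xi)\ge1/e$. Hence $\xi$ is bounded independently of $L$. Together with the convexity of $E(M)$, this proves (1).

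***Conclusion.*** A nonzero sublattice imbalance is enough to produce a magnetisation plateau in any connected, periodic, unfrustrated Heisenberg antiferromagnet. The plateau found numerically in [2] is therefore a general property of ferrimagnets. It persists in every dimension, for any unit cell and for arbitrarily unequal couplings. For two spins per cell, (2) also bounds the deviation of the whole magnetisation curve from the classical one, by an amount independent of the spins.

The constant $\Delta$ in (1) is not evaluated, and (2) is much less precise than the numerical estimates. We have not derived the square-root onset or the low-temperature specific heat reported in [2]. The values in [2,3] suggest that the spin wave gap $z(S-s)J$ is itself a lower bound on $H_{c1}$, which remains to be proved.

---

[1] E. Lieb and D. Mattis, J. Math. Phys. **3**, 749 (1962).

[2] K. Maisinger, U. Schollwöck, S. Brehmer, H.-J. Mikeska and S. Yamamoto, Phys. Rev. B **58**, R5908 (1998).

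[3] W. Zheng and J. Oitmaa, arXiv:cond-mat/0301580.

[4] G.-S. Tian, Phys. Rev. B **56**, 5355 (1997).

[5] M. Suzuki and M. E. Fisher, J. Math. Phys. **12**, 235 (1971); B. Wong, S. Bravyi, D. Gosset and Y. Liu, arXiv:2602.03605.

[6] C. Rayudu and J. Takahashi, arXiv:2607.10765.

[7] S. Bravyi, D. Gosset, Y. Liu and B. Wong, arXiv:2607.14401.

[8] D. Wei, arXiv:2609.26802.

[9] OpenAI, *The periodic spin-one Haldane gap*, preprint (2026); T. Grover, arXiv:2611.07400; S. Lu, arXiv:2611.11049.

[10] J. Borcea and P. Brändén, Invent. Math. **177**, 541 (2009).

[11] Y.-B. Choe, J. G. Oxley, A. D. Sokal and D. G. Wagner, Adv. Appl. Math. **32**, 88 (2004).

[12] B. Simon, Commun. Math. Phys. **77**, 111 (1980); E. H. Lieb, *ibid.* **77**, 127 (1980).

[13] M. Aizenman and B. Nachtergaele, Commun. Math. Phys. **164**, 17 (1994).

[14] S. Liang, B. Douçot and P. W. Anderson, Phys. Rev. Lett. **61**, 365 (1988).

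[15] M. B. Hastings and T. Koma, Commun. Math. Phys. **265**, 781 (2006).

[16] E. H. Lieb and D. W. Robinson, Commun. Math. Phys. **28**, 251 (1972).
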